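\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[round]{natbib}
\newtheorem{proposition}{Proposition}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}

\begin{document}
\title{\bf Steel's Conjecture for the General Markov Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The general Markov model gives every edge of an evolutionary tree its own
transition matrix. For deep trees, existing guarantees for learning this model
require sequences whose length is polynomial in the number $n$ of leaves.
Steel's conjecture, in its broad form, predicts that $O(\log n)$ sites suffice
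whenever the leaves retain information about ancestral states. We settle this
prediction for nondegenerate general Markov models in the interior of the
reconstruction phase. It is true for two states. It is false for every larger
alphabet, where $n^{\Omega(1)}$ sites can be necessary. It becomes true for
every alphabet if the leaves retain information about every contrast between
ancestral states. Under this condition, we give a polynomial-time estimator that
recovers any binary tree from $O(\log n)$ sites and, from $k$ sites, estimates
all transition matrices at the optimal rate $\sqrt{(\log n)/k}$. We do not
assume reversibility, a shared rate matrix, discretized branch lengths, or the
Kesten--Stigum bound.
\end{abstract}

\section{Introduction}\label{sec:intro}

In phylogenetics, researchers infer the tree relating $n$ species from aligned
sequences of length $k$. Counting trees shows that $k$ must be at least of order
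$\log n$. Methods that compare the observed sequences directly can need
polynomially many sites, because correlations decay exponentially along the
tree. \citet{steel01} conjectured that this cost disappears in the two-state
symmetric model when ancestral states can be estimated from the leaves. His
conjecture has since come to stand for a general principle: if ancestral
reconstruction is solvable, then logarithmically many sites suffice to recover
the tree \citep{mossel04,rochsly17}. \citet{peresroch11} describe its extension
to more general transition matrices as a major open problem.

The known cases all have one rate matrix shared by the entire tree. An ancestral
state can then be estimated by a rule that is specified in advance, up to one
scalar per edge. In the general Markov model, no such rule is available. The
relation between a subtree and its root must be learned anew at every vertex,
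from data that are already the output of earlier estimation steps. Does Steel's
principle survive in this setting?

We show that the answer depends on the number $q$ of states. Throughout, we
consider nondegenerate models in the interior of the reconstruction phase,
meaning that ancestral information survives a small amount of additional noise.
For $q=2$, the principle holds. For every $q\geq3$, it fails: we construct
models in which ancestral reconstruction is solvable at every vertex, but no
method recovers the tree from $n^{1/100}$ sites
(Proposition~\ref{prop:lower}). The principle holds for all $q$ under
\emph{full solvability}, which requires the leaves to distinguish any two
distributions of the ancestral state and is equivalent to solvability when
$q=2$. Under this condition, we recover the tree in polynomial time from
$O(\log n)$ sites and estimate every transition matrix at the optimal rate
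(Proposition~\ref{prop:main}).

Our estimator treats the three branches at an unobserved vertex as three
conditionally independent measurements of its state, each with an unknown error
distribution. It compresses every branch into a proxy with boundedly many
values. The analysis has three parts. A calibration argument shows that
compression errors do not accumulate with depth. An exchangeability argument
allows the same sites to be used at every vertex. Finally, a dynamic program
finds the tree while preserving the conditional independence of the proxies.

\paragraph{Related literature.}
For the two-state symmetric model, \citet{mossel04} proved Steel's conjecture on
balanced trees, and \citet{dmr11} proved it on arbitrary trees with discretized
branch lengths; see also \citet{mhr13} and \citet{rochsly17}. \citet{roch10}
treated a shared reversible rate matrix with discretized lengths in the regime
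of \citet{ks66}. \citet{mrs11} went beyond that regime for symmetric models with
many states. The closest work on unknown parameters is \citet{mrs13}, who remove
discretization for reversible models on balanced trees using $O(\log^2n)$ sites.
They leave open how to avoid fresh samples at each level and how to handle
general trees. We overcome both obstacles under full solvability. The results
for a shared reversible rate matrix need only one eigenfunction to survive, so
they are not all special cases of ours. Proposition~\ref{prop:lower} shows that
one surviving contrast is insufficient in the general model.

For the general Markov model, the best guarantees that we know are polynomial in
$n$ on deep trees \citep{essw99,cgg01,mosselroch06}. More recently,
\citet{clr25} analyze likelihood estimation of branch lengths in the two-state
symmetric model, also with polynomially many sites. \citet{kfw26} obtain
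depth-independent sample sizes by recursively clustering learned latent
variables in the random hierarchy model. There, the tree is fixed and each
parent is a function of its children.

We use several established tools. Identification from three conditionally
independent measurements is due to \citet{kruskal77} and, in phylogenetics,
\citet{chang96}. Calibration, which inverts a measurement channel to obtain
unbiased surrogates for latent indicators, appears in \citet{kurokipearl14} and
in \citet{nakamuraimai26}, who combine such surrogates so that only products of
errors remain. Our compression rule is a version of the information bottleneck
\citep{tpb99}, and our quartet test is that of \citet{anandkumar11}. Reducing
errors over blocks of levels follows \citet{mossel04}. For known binary
symmetric channels, \citet{jklm19} study messages with bounded alphabets, and
\citet{grp20} analyze quantization by channel comparison.

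\paragraph{Organization of the paper.}
Section~\ref{sec:examples} describes two examples. Section~\ref{sec:framework}
states the assumptions and two properties of proxies, and
Section~\ref{sec:estimation} gives the estimator and its guarantee.
Section~\ref{sec:lower} constructs the counterexample, and
Section~\ref{sec:conclusion} lists remaining questions. The appendix contains
the proofs of the propositions.

\section{Motivating Examples}\label{sec:examples}

\subsection{Nucleotide Substitution with Lineage-Specific Rates}

Suppose that each lineage has its own substitution rates, so that nucleotide
frequencies drift across the tree. The log-determinant distance identifies the
tree in this setting \citep{steel94}, but its estimates deteriorate
exponentially with depth. When branches are short, the leaves are informative
about all ancestors. Yet the weights of a linear ancestral estimator involve
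products of many unknown matrices, and $O(\log n)$ sites determine these
matrices only to constant uniform accuracy. We therefore need an estimator that
corrects its own errors.

\subsection{Asymmetric Gain and Loss of Binary Characters}

Next, consider a character that is either present or absent, with gain and loss
probabilities that vary across edges. For sufficiently asymmetric transitions,
ancestral reconstruction is solvable beyond the Kesten--Stigum bound
\citep{mossel01}, where linear estimators fail \citep{mosselperes03}. A method
that covers this example must learn a nonlinear estimator, and its analysis
cannot rely on an explicit formula for the threshold.

\section{The Proposed Framework}\label{sec:framework}

\subsection{The General Markov Model}

Let $T$ be an unrooted tree with $n\geq4$ labeled leaves whose internal vertices
have degree three. Each vertex $v$ has a state $X_v\in[q]=\{1,\ldots,q\}$, and
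these states form a Markov chain indexed by $T$. We observe the leaf states in
$k$ independent copies, called sites.

Let the row vector $p_v$ be the law of $X_v$, and put
$D_v=\operatorname{diag}(p_v)$. For any vertices $u$ and $v$, let $P_{uv}$ be
the joint probability matrix of $(X_u,X_v)$, and define
\[
M_{uv}=D_u^{-1}P_{uv},\qquad R_{uv}=D_u^{-1/2}P_{uv}D_v^{-1/2}.
\]
Thus $M_{uv}$ is the transition matrix. The singular values of $R_{uv}$ lie in
$[0,1]$, and the log-determinant distance $d(u,v)=-\log|\det R_{uv}|$ is
additive along paths. We impose the usual bounds on state frequencies and edge
lengths.

\begin{assumption}[Nondegeneracy]\label{ass:nondeg}
For some $\alpha>0$, every entry of every $p_v$ is at least $\alpha$, and every
edge $uv$ satisfies $\alpha\leq|\det R_{uv}|\leq1-\alpha$.
\end{assumption}

Deleting an edge splits the vertices of $T$ into two \emph{clades}. The root
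$v_C$ of a clade $C$ is its endpoint of the deleted edge. Unless $C$ is a single
leaf, removing $v_C$ from $C$ leaves two \emph{child clades}.

A \emph{channel} is a nonnegative matrix with unit row sums. For a matrix or
vector $E$, we write $|E|_1$ for the sum of the absolute values of its entries
and $\|E\|$ for the largest such sum over one row. For a channel $W$ with $q$
rows, let
\[
\tau(W)=\min\{|zW|_1: z\in\mathbb R^q,\ |z|_1=1\}.
\]
This is essentially the value of observation of \citet{ekm07}. Two input laws at
distance $t$ produce output laws at distance at least $\tau(W)t$.

\subsection{Solvability of Ancestral Reconstruction}

Fix $\eta\in(0,1/4]$ and $\beta\in(0,1]$. The \emph{noisy model} replaces the
transition matrix on each edge by
\[
M^\eta_{uv}=M_{uv}N_v,\qquad N_v=(1-\eta)I+\eta\one p_v.
\]
This operation preserves all marginals and does not depend on how the edges are
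oriented. Let $V_C$ be the channel from $X_{v_C}$ to the leaf states of $C$ in
the noisy model.

\begin{assumption}[Solvability]\label{ass:weak}
For every clade $C$, there are states $x,x'$ with
$|V_C(x,\cdot)-V_C(x',\cdot)|_1\geq\beta$.
\end{assumption}

\begin{assumption}[Full solvability]\label{ass:full}
For every clade $C$, $\tau(V_C)\geq\beta$.
\end{assumption}

Assumption~\ref{ass:weak} is the standard definition of solvable reconstruction,
imposed at every vertex. The constant $\eta$ may be arbitrarily small, and it
expresses that the model is strictly inside the reconstruction phase. It plays
the role of the strict inequality on branch lengths in Steel's original
conjecture. The next result covers both examples of Section~\ref{sec:examples}.
A \emph{lumping} of a matrix $M$ is a partition of $[q]$ such that $M$ preserves
the space of functions that are constant on its blocks.

\begin{proposition}[Sufficient conditions for full solvability]\label{prop:suff}
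Under Assumption~\ref{ass:nondeg}, each of the following implies
Assumption~\ref{ass:full}, with constants that do not depend on $T$.
\begin{enumerate}[label=(\roman*)]
\item $q=2$ and Assumption~\ref{ass:weak} holds.
\item For a fixed $\theta>1/\sqrt2$, all singular values of $R_{uv}$ are at
least $\theta$ on every edge. In particular, it suffices that every edge has
$d(u,v)\leq g$ for a fixed $g<\log\sqrt2$.
\item The chain starts in stationarity at an internal vertex and uses one fixed
matrix $M$ on all edges, $M$ has only the two trivial lumpings, and
reconstruction for $M^\eta$ is solvable on the infinite binary tree.
\end{enumerate}
\end{proposition}

Appendix~\ref{app:suff} contains the proof.

\subsection{Measuring Ancestral States with Learned Proxies}

Fix a finite alphabet $\cY$. A \emph{proxy} for a clade $C$ is a sequence
$Y\in\cY^k$ that is a deterministic function of the leaf sequences in $C$, such
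that permuting the input sites permutes $Y$ in the same way. Each entry of $Y$
may depend on all $k$ sites. The \emph{empirical channel} $W(x,y)$ of the proxy
is the frequency of $Y=y$ among the sites with $X_{v_C}=x$, with a uniform row
if there are no such sites. This channel is random and unobserved.

However a proxy was fitted, it behaves toward the rest of the tree as if it had
been drawn independently at each site from its empirical channel.

\begin{proposition}[Conditional independence without sample splitting]
\label{prop:reuse}
Let $Y_1,\ldots,Y_r$, with $r\leq4$, be proxies for disjoint clades
$C_1,\ldots,C_r$, with empirical channels $W_1,\ldots,W_r$. Let the vertex $u$
lie outside these clades or be one of their roots. Let $\widehat P$ be the
empirical law of $(X_u,Y_1,\ldots,Y_r)$ over the $k$ sites. Let $Q$ be the law
of the vector obtained by drawing $X$ from the model and then drawing each $Y_j$
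independently from $W_j(X_{v_{C_j}},\cdot)$. For all $\xi>0$,
\[
\Pr(|\widehat P-Q|_1>\xi)\leq c_1\exp(-c_2k\xi^2),
\]
where $c_1,c_2>0$ depend only on $q$ and $|\cY|$.
\end{proposition}

The proof is in Appendix~\ref{app:reuse}. We must also ensure that proxies
remain informative as they are combined. We measure lost information by the
deficiency of \citet{lecam64},
\[
\delta(W,U)=\min_{K\text{ a channel}}\|WK-U\|,
\]
which is the error in simulating $U$ from the output of $W$. Let $W\odot W'$
denote the channel that reports conditionally independent outputs of $W$ and
$W'$.

\begin{proposition}[Stability under repeated compression]\label{prop:stable}
Under Assumptions~\ref{ass:nondeg} and~\ref{ass:full}, there is
$\zeta=\zeta(q,\alpha,\beta,\eta)>0$ with the following property. Let $(W_C)$ be
channels indexed by the clades, with $\delta(W_C,I)=0$ when $C$ is a leaf.
Suppose that
\begin{equation}\label{eq:onestep}
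\delta\bigl(W_C,\ (M_{vv_1}W_{C_1})\odot(M_{vv_2}W_{C_2})\bigr)\leq\zeta
\end{equation}
whenever $C$ has root $v$, its child clades $C_1,C_2$ have roots $v_1,v_2$, and
$\tau(W_{C_j})\geq\beta/4$ for $j=1,2$. Then $\tau(W_C)\geq\beta/4$ for every
clade $C$.
\end{proposition}

Appendix~\ref{app:stable} proves this result. A direct use of the triangle
inequality would double the error at every level. Instead, we compare $W_C$ with
the noisy model over a block of levels. One faulty input at the bottom of the
block barely changes the posterior at the top. We cancel most of its effect by a
signed correction built from calibrated surrogates of the root state, and the
added noise makes the corrected kernel nonnegative. Two faulty inputs contribute
only a product of errors.

\section{Estimation of the Tree and Its Parameters}\label{sec:estimation}

The estimator uses an integer $m\geq q$ and a threshold $\gamma>0$. Both depend
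only on $(q,\alpha,\beta,\eta)$ and are specified in
Equation~\eqref{eq:constants}. We take $\cY=[m]^2$ and regard $[q]$ as a subset
of $\cY$. All ties are broken by orders fixed in advance.

A \emph{candidate} is a rooted binary tree on a subset of the leaves. We
identify each of its nodes with the candidate below that node. For candidates
$A,B$ with disjoint leaf sets, the \emph{join} $A\vee B$ has children $A$ and
$B$, ordered by their smallest leaf labels.

Each candidate $A$ carries a sequence $Y_A\in\cY^k$, and $\widehat P_{AB}$
denotes the empirical joint probability matrix of $(Y_A,Y_B)$. A leaf carries
its observed sequence. To form a join, we compress $Y_A$ while retaining its
association with $Y_B$:
\begin{equation}\label{eq:compress}
c_{A|B}\in\operatorname*{argmin}_{c:\cY\to[m]}\ \min_K\
\bigl|\widehat P_{BA}-\widehat P_{BA}\,cK\bigr|_1 .
\end{equation}
Here $c$ is viewed as a zero-one channel, and $K$ ranges over channels from
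$[m]$ to $\cY$. We then set $Y_{A\vee B}=(c_{A|B}(Y_A),c_{B|A}(Y_B))$ site by
site.

Let $\sigma_l$ denote the $l$th largest singular value. Given nodes
$F_1,\ldots,F_4$, put
$\widehat d_{ij}=-\sum_{l=1}^q\log\sigma_l(\widehat P_{F_iF_j})$. A join
\emph{passes} if the following holds for any four of its nodes that have depth
at most four and disjoint leaf sets. When they are numbered so that the join
displays the quartet $F_1F_2|F_3F_4$,
\begin{equation}\label{eq:test}
\min_{i\neq j}\sigma_q(\widehat P_{F_iF_j})\geq\gamma
\quad\text{and}\quad
\widehat d_{12}+\widehat d_{34}<
\min\{\widehat d_{13}+\widehat d_{24},\ \widehat d_{14}+\widehat d_{23}\}.
\end{equation}

Exponentially many candidates may pass, so we retain only some of them. If $A$
is a leaf, let $\ell(A)$ consist of its label. Otherwise, let $\ell(A)$ consist
of the smallest leaf label in each child of $A$. The \emph{key} of $A\vee B$ is
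$\{\ell(A),\ell(B)\}$, and each leaf is its own key. There are at most $n^4$
keys. The estimator has four steps.

\begin{enumerate}
\item Let $\cL_0$ be the set of leaves. For $t=1,\ldots,n$, collect the leaves
and all passing joins of two members of $\cL_{t-1}$. Form $\cL_t$ by keeping,
for each key that occurs, one candidate with the largest number of leaves.

\item Let $\widehat T$ be a member of $\cL_n$ with $n$ leaves, with its root
suppressed, and report failure if there is none. Compute $Y_C$ for every clade
$C$ of $\widehat T$, viewing $C$ as a candidate.

\item At each internal vertex $v$, fit a latent class model to the sequences of
the three components of $\widehat T-v$. Specifically, let $\Theta$ be the set of
$\vartheta=(p,G_1,G_2,G_3)$ in which $p$ is a law on $[q]$ with entries at least
$\alpha/2$ and each $G_j$ is a channel from $[q]$ to $\cY$ with
$\tau(G_j)\geq\alpha^2\beta/8$. Among the points of $\Theta$ whose coordinates
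are multiples of $1/k$, minimize the $\ell_1$ distance between the empirical law
of the three sequences and
\[
\Phi(\vartheta)=\sum_{x=1}^q p(x)\,
G_1(x,\cdot)\otimes G_2(x,\cdot)\otimes G_3(x,\cdot).
\]

\item For each edge $uv$, choose a component $C$ of $\widehat T-u$ that does not
contain $v$, and let $\widehat G$ be its channel fitted at $u$. If $u$ is a
leaf, take $C=\{u\}$ and $\widehat G=(I\ \,0)$. Choose $C'$ and $\widehat G'$ at
$v$ in the same way. With $+$ denoting the pseudoinverse, obtain
$\widehat M_{uv}$ by normalizing the rows of
$(\widehat G^\top)^+\widehat P_{CC'}(\widehat G')^+$ to sum to one.
\end{enumerate}

\begin{proposition}[Recovery from logarithmically many sites]\label{prop:main}
Under Assumptions~\ref{ass:nondeg} and~\ref{ass:full}, there is
$c=c(q,\alpha,\beta,\eta)$ such that the following holds for every $s\geq0$ and
$k\geq c(\log n+s)$. With probability at least $1-e^{-s}$, we have
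$\widehat T=T$ and, after relabeling the states at each internal vertex,
\[
\max_{\text{edges }uv}\|\widehat M_{uv}-M_{uv}\|
\leq c\sqrt{\frac{\log n+s}{k}}.
\]
For fixed $(q,\alpha,\beta,\eta)$, the running time is polynomial in $n$ and
$k$. When $q=2$, Assumption~\ref{ass:weak} may replace
Assumption~\ref{ass:full}.
\end{proposition}

The proof is in Appendix~\ref{app:main}. Both orders are optimal, already for
the symmetric models whose nontrivial edge eigenvalues lie in $[0.8,0.9]$, which
Proposition~\ref{prop:suff}(ii) covers. Indeed, the success probability of any
estimator, averaged over all trees, is at most $q^{nk}/(2n-5)!!$. This forces
$k=\Omega(\log n)$. Next, fix the tree and set every such eigenvalue to $0.8$,
except for the value $0.8+t$ on one unknown pendant edge. These $n$ alternatives
have pairwise Kullback--Leibler divergence $O(kt^2)$, and some edge separates
any two of them by order $t$ in absolute determinant, regardless of labeling.
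Fano's inequality gives a lower bound of order $\sqrt{(\log n)/k}$.

\section{Examining the Solvability Assumption}\label{sec:lower}

We now show that Assumption~\ref{ass:weak} cannot replace
Assumption~\ref{ass:full} on any larger alphabet.

\begin{proposition}[Failure under ordinary solvability]\label{prop:lower}
For each $q\geq3$, there are $\alpha,\beta>0$ such that the following holds with
$\eta=1/100$. Let $n=8\cdot64^h$ and $k\leq n^{1/100}$. For every estimator,
there is a model satisfying Assumptions~\ref{ass:nondeg} and~\ref{ass:weak}
under which it recovers $T$ with probability at most $1/3+o(1)$ as $h\to\infty$.
When $q\geq4$, every edge matrix of this model can be taken to be the
exponential of a rate matrix.
\end{proposition}

The construction is as follows. Choose a set $\cB$ of $r$ states, where $r=2$ if
$q=3$ and $r=3$ otherwise. Let $p$ spread mass $3/4$ uniformly over $\cB$ and
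mass $1/4$ uniformly over the other states. Let the channel $\Pi$ resample
states in $\cB$ uniformly within $\cB$ and fix all other states. Define
\[
M(a,b)=\one p+a(\Pi-\one p)+b(I-\Pi).
\]
The parameter $b$ governs contrasts within $\cB$, and $a$ governs the remaining
contrasts. Put $\Gamma=I-\Pi$ if $q=3$. Otherwise, put
$\Gamma=(\Sigma-\Sigma^\top)/\sqrt3$, where the permutation matrix $\Sigma$
cycles $\cB$ and fixes the other states.

Take four complete binary trees of height $6h+1$, and connect their roots by
five central edges in one of the three possible quartet topologies. Every vertex
has marginal $p$. Within the four subtrees, an edge has level $j$ if its upper
endpoint has height $j$, and the downward transition matrices are as follows.
\begin{center}
\begin{tabular}{ll}
\toprule
Edges & Transition matrix\\
\midrule
Levels $1,\ldots,h$ & $M(0.9,0.25)$\\
Each edge $e$ at level $h+1$ & $M(0.95,0)+s_e\Gamma/20$, with $s_e\in\{-1,1\}$\\
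Levels $h+2,\ldots,5h+1$ & $M(0.95,0.95)$\\
Levels $5h+2,\ldots,6h+1$ and central edges & $M(0.4,0.75)$\\
\bottomrule
\end{tabular}
\end{center}

Contrasts within $\cB$ become very weak in the lowest levels. An observer who
knows the signs $s_e$ can restore them by pooling over the middle levels, and
they are the only contrasts that survive the top levels. With the signs unknown,
their first-order contribution to the likelihood cancels, and too little
information remains to resolve the central quartet. Unknown edge-specific
relabelings were used as an obstacle to learning by \citet{mossel16}, and our
treatment of the top levels uses the percolation argument of \citet{mossel03}.
Appendix~\ref{app:lower} gives the proof.

\section{Concluding Remarks}\label{sec:conclusion}

In the interior of the reconstruction phase, Steel's principle holds for the
general Markov model exactly when there are two states. Under full solvability,
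the tree and all its transition matrices can be learned at optimal rates for any
number of states.

Several questions remain. Our estimator needs lower bounds on $\alpha$, $\beta$,
and $\eta$, and its constants and running time are too large for direct use. We
make no claim at the boundary $\eta=0$. Finally, particular submodels can be
learned without full solvability, and it would be useful to determine how much
shared structure across edges makes this possible.

\appendix
\setcounter{equation}{0}
\renewcommand{\theequation}{S\arabic{equation}}
\renewcommand{\thesection}{S\arabic{section}}

\section{Proofs}

We use the following consequences of the definitions. Deficiency satisfies the
triangle inequality, and for channels of compatible sizes,
\begin{gather*}
\delta(MW,MU)\leq\delta(W,U),\qquad
\delta(W\odot W',U\odot U')\leq\delta(W,U)+\delta(W',U'),\\
\tau(MW)\geq\tau(M)\tau(W),\qquad \tau(W)\geq\tau(U)-\delta(W,U).
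\end{gather*}
Taking $K=(1-\eta)I+\eta\one p_vW$ shows that $\delta(W,N_vW)=0$. We also have
$\tau(N_v)\geq1-2\eta\geq1/2$. Finally, every edge satisfies
$\tau(M_{uv})\geq\alpha^2$. Indeed,
$\sigma_q(R_{uv})\geq|\det R_{uv}|\geq\alpha$, so
\[
|zM_{uv}|_1\geq|zD_u^{-1/2}R_{uv}D_v^{1/2}|_2
\geq\alpha^{3/2}|zD_u^{-1/2}|_2\geq\alpha^{3/2}|z|_1 .
\]

\subsection{Proof of Proposition~\ref{prop:suff}}\label{app:suff}

We first record the standard second-moment calculation for linear estimators
\citep[cf.][]{mosselperes03}. Functions are treated as column vectors.

\begin{lemma}[Unbiased estimators]\label{lem:linear}
Let $C$ have root $v$, and take expectations in the noisy model.
\begin{enumerate}[label=(\alph*)]
\item If $S_1,S_2$ are functions of the leaves of the two child clades with
$\E[S_j\mid X_v]=\psi(X_v)$, then $S=(S_1+S_2)/2$ satisfies $V_CS=\psi$ and
$\E S^2=\frac12\E\psi(X_v)^2+\frac14(\E S_1^2+\E S_2^2)$.
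\item If $V_CS=\psi$, then $(z\psi)^2\leq|zV_C|_1\,|z|_1\,\E S^2/\alpha$ for
every row vector $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Conditional independence gives $\E S_1S_2=\E\psi(X_v)^2$, which proves (a). For
(b), apply the Cauchy--Schwarz inequality to $z\psi=\sum_y(zV_C)(y)S(y)$ and use
$|(zV_C)(y)|\leq|z|_1(p_vV_C)(y)/\alpha$.
\end{proof}

\paragraph{Part (i).}
Let $z$ have coordinate sum $t$, so that $|t|\leq|zV_C|_1$. The vector
$z_0=z-(t,0)$ is a multiple of $(1,-1)$, and hence
$|z_0V_C|_1\geq(\beta/2)|z_0|_1$. It follows that
$(\beta/2)|z|_1\leq|z_0V_C|_1+|t|\leq3|zV_C|_1$. Thus $\tau(V_C)\geq\beta/6$.

\paragraph{Part (ii).}
Choose $\eta$ so that $\theta'=(1-\eta)\theta>1/\sqrt2$. The matrix
$M^\eta_{uv}$ maps the centered functions in $L^2(p_v)$ onto those in
$L^2(p_u)$, and the inverse of this map has norm at most $1/\theta'$. Put
$\mu=\theta'^2/(2\theta'^2-1)\geq1$, which solves
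$\mu=1/2+\mu/(2\theta'^2)$. By induction and Lemma~\ref{lem:linear}(a), every
centered $\psi$ equals $V_CS$ for some $S$ with $\E S^2\leq\mu\E\psi^2$. Adding
constants extends this statement to all $\psi$. Lemma~\ref{lem:linear}(b), with
$\psi=\operatorname{sign}(z)$, now gives $\tau(V_C)\geq\alpha/\mu$.

\paragraph{Part (iii).}
Let $G_j$ be the channel from the root to level $j$ of the infinite binary tree
with edge matrix $M^\eta$. The sets
$\mathcal K_j=\{G_jS:|S|_\infty\leq1\}$ are compact, convex, symmetric, and
decreasing in $j$. Solvability means that
$\inf_j|G_j(x,\cdot)-G_j(x',\cdot)|_1>0$ for some $x,x'$. By compactness,
$\mathcal K=\bigcap_j\mathcal K_j$ then contains a nonconstant function.

Let $\mathcal H$ be the span of $\mathcal K$, which includes the constants.
Multiplying estimators from the two subtrees shows that
$(M^\eta\psi)(M^\eta\psi')\in\mathcal H$ for all $\psi,\psi'\in\mathcal H$.
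Taking $\psi'=\one$ and using invertibility gives
$M^\eta\mathcal H=\mathcal H$. Hence $\mathcal H$ is an algebra of functions
preserved by $M$, and so it consists of the functions constant on the blocks of
a lumping. Therefore $\mathcal H=\mathbb R^q$, and $\mathcal K$ contains a cube
$[-b,b]^q$ with $b>0$. This gives $\tau(G_j)\geq b$ for every $j$.

If a clade $C$ does not contain the starting vertex, then $G_j$ can be simulated
from $V_C$ for large $j$, so $\tau(V_C)\geq b$. Every other clade has a child
clade of this kind, and so has $\tau(V_C)\geq\alpha^2b/2$. \qed

\subsection{Proof of Proposition~\ref{prop:reuse}}\label{app:reuse}

Write $v_j=v_{C_j}$. Define the sequences $Z_0=(X_u,X_{v_1},\ldots,X_{v_r})$ and
$Z_j=(Z_{j-1},Y_j)$, and let $\widehat P_j$ be the empirical law of $Z_j$. Each
of these laws has at most $n_0=q^5|\cY|^4$ cells.

Fix $j\geq1$, and condition on the states at all sites of all vertices outside
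$C_j\setminus\{v_j\}$. This fixes $Z_{j-1}$. By the Markov property, the
conditional law of the data in $C_j$ is invariant under permutations of the
sites that preserve the sequence $X_{v_j}$. Such permutations rearrange $Y_j$
and leave $W_j$ unchanged. Consequently, after we also condition on $W_j$, the
entries of $Y_j$ on the sites with $X_{v_j}=x$ are a uniformly random
arrangement of a fixed multiset.

Let $z$ be a value of $Z_{j-1}$ whose $v_j$ coordinate is $x$. The count
$k\widehat P_j(z,y)$ is then hypergeometric, with at most $k$ draws and mean
$k\widehat P_{j-1}(z)W_j(x,y)$. The inequality of \citet{hoeffding63}, which
also holds for sampling without replacement, gives
\[
\Pr\bigl(|\widehat P_j(z,y)-\widehat P_{j-1}(z)W_j(x,y)|>t\bigr)
\leq2e^{-2kt^2}.
\]
The same bound compares each cell of $\widehat P_0$ with its population value.
Take $t=\xi/(5n_0)$ and a union bound over all cells and all $j$. Appending a
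coordinate through a channel preserves $\ell_1$ distance, so the at most five
errors add up to at most $\xi$. Summing out $X_{v_1},\ldots,X_{v_r}$ completes
the proof. \qed

\subsection{Proof of Proposition~\ref{prop:stable}}\label{app:stable}

Put $U_C=N_{v_C}V_C$, so that $\tau(U_C)\geq\beta/2$. For a clade that is not a
leaf,
\begin{equation}\label{eq:recursion}
V_C=(M_{vv_1}U_{C_1})\odot(M_{vv_2}U_{C_2}).
\end{equation}
Expand this recursion for $h$ levels, stopping earlier at leaves. It expresses
$V_C$ in terms of at most $2^h$ \emph{inputs} $U_1,\ldots,U_r$, each of the form
$U_{C'}$ for a subclade $C'$. Accordingly, we write an outcome of $V_C$ as
$y=(y_1,\ldots,y_r)$.

\begin{lemma}[Error reduction by calibration]\label{lem:block}
There are $h\geq1$ and $\epsilon\in(0,\beta/4]$, depending only on
$(q,\alpha,\beta,\eta)$, with the following property. Replace each input $U_i$
by a channel $U_i'$ with $\|U_i'-U_i\|\leq\epsilon$, leaving the inputs at
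depths less than $h$ unchanged. The resulting channel $V'$ satisfies
$\delta(V',U_C)\leq\epsilon/2$.
\end{lemma}

\begin{proof}
Write $V=V_C$, $v=v_C$, and $\nu=p_vV$. All entries of $V$ are positive. The
likelihood ratio vector $\Lambda(y)=V(\cdot,y)/\nu(y)$ lies in
$[0,1/\alpha]^q$. By the distance between two outcomes, we mean
$|\Lambda(y)-\Lambda(y')|_\infty$. Put $\rho=\beta\eta/(12q)$, and partition
$[0,1/\alpha]^q$ into $J$ cells of diameter at most $\rho/2$.

\medskip\noindent\textbf{STEP 1: Bounding the influence of one input.}
If input $i$ belongs to a subclade $C'$ at depth $h$, then
\[
V(\cdot,y)=E_1M_1^\eta E_2M_2^\eta\cdots E_hM_h^\eta\,V_{C'}(\cdot,y_i).
\]
Here the $M_j^\eta$ are the noisy transition matrices along the path, and the
$E_j$ are positive diagonal matrices that do not depend on $y_i$. Consider
Hilbert's projective distance
$d_H(a,b)=\max_{x,x'}\log\{a_xb_{x'}/(a_{x'}b_x)\}$, which positive diagonal
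matrices preserve. Each $M_j^\eta$ has entries in $[\eta\alpha,1]$, so it maps
the nonzero nonnegative vectors into a set of diameter at most
$d_0=-2\log(\eta\alpha)$. By the theorem of \citet{birkhoff57}, it therefore
contracts $d_H$ by the factor $\tanh(d_0/4)<1$.

Thus, changing $y_i$ moves $\Lambda(y)$ by at most $d_0\tanh(d_0/4)^{h-1}$ in
$d_H$. Since $p_v\Lambda(y)=1$ for all $y$, the same quantity bounds the change
in the logarithm of each coordinate. Choose $h$ so that changing one such $y_i$
moves an outcome by distance at most $\rho/2$. Then set
\[
\lambda=\frac{\alpha2^{-h}}{8J},\qquad \epsilon=2^{-h}\rho\lambda .
\]

\medskip\noindent\textbf{STEP 2: Grouping the outcomes.}
Call an outcome \emph{light} if its closed ball of radius $\rho$ has
$\nu$-mass less than $\lambda$. Among the other outcomes, choose a maximal set
of centers with mutual distances greater than $2\rho$. Assign each outcome
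within $2\rho$ of a center to a nearest center. Each resulting group has
diameter at most $4\rho$. It also has mass at least $\lambda$, because it
contains the ball of radius $\rho$ about its center. By maximality, the set
$\cR$ of unassigned outcomes contains only light outcomes.

Let $\cZ$ be the set of outcomes within $\rho/2$ of $\cR$. If one of the $J$
cells meets $\Lambda(\cZ)$, then all outcomes in that cell are within $\rho$ of
one light outcome. Hence $\nu(\cZ)\leq J\lambda$.

\medskip\noindent\textbf{STEP 3: Bounding the error on unassigned outcomes.}
Let $V^{(i)}$ be the channel in which only the first $i$ inputs are replaced.
Then $\|V^{(i)}-V\|\leq2^h\epsilon=\rho\lambda$ for every $i$. If $x_i$ denotes
the state fed to input $i$, then
\[
(V^{(i)}-V^{(i-1)})(x,y)
=\sum_{x_i}\Pr(x_i,y_{-i}\mid x)\,(U_i'-U_i)(x_i,y_i),
\]
where the probability refers to the model defining $V^{(i-1)}$. This difference
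vanishes unless input $i$ has depth $h$. In that case, if $y_{-i}$ has one
completion in $\cR$, then all its completions lie in $\cZ$ by Step 1. The sum of
the absolute differences over $y\in\cR$ is therefore at most
$\epsilon V^{(i-1)}(x,\cZ)$. Summing over $i$ yields, for every $x$,
\begin{equation}\label{eq:rare}
\sum_{y\in\cR}|V'(x,y)-V(x,y)|
\leq2^h\epsilon\Bigl(\frac{J\lambda}{\alpha}+2^h\epsilon\Bigr)
\leq\frac\epsilon4 .
\end{equation}

\medskip\noindent\textbf{STEP 4: Correcting the remaining error.}
Let the channel $K_0$ resample each assigned outcome from $\nu$ restricted to
its group, and let it fix the outcomes in $\cR$. Put $\Delta=V-V'K_0$. For $y$
in a group $g$,
\[
\frac{\Delta(x,y)}{\nu(y)}
=\Bigl\{\Lambda_x(y)-\frac{V(x,g)}{\nu(g)}\Bigr\}
+\frac{V(x,g)-V'(x,g)}{\nu(g)}.
\]
The first term has absolute value at most $4\rho$, since $V(x,g)/\nu(g)$ is an
average of $\Lambda_x$ over $g$. The second has absolute value at most $\rho$.
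On $\cR$, we have $\Delta=V-V'$. Define
\[
H(x,y)=\Delta(x,y)\one\{y\notin\cR\}+\nu(y)\sum_{y'\in\cR}\Delta(x,y').
\]
The rows of $H$ sum to zero. By Equation~\eqref{eq:rare},
$|H(x,y)|\leq6\rho\nu(y)$ and $\|H-\Delta\|\leq\epsilon/2$.

Since $\tau(V')\geq\beta-\rho\lambda\geq\beta/2$, the functional
$zV'\mapsto z_x$ has norm at most $2/\beta$ on the row space of $V'$ with the
$\ell_1$ norm. The Hahn--Banach theorem thus gives a matrix $S$ with $V'S=I$ and
all entries at most $2/\beta$ in absolute value. Its columns are the calibrated
surrogates for the indicators of the root state. Now set
\[
K=(1-\eta)(K_0+SH)+\eta\one\nu .
\]
The rows of $K$ sum to one. Its entries are nonnegative because
$|(SH)(y',y)|\leq(2q/\beta)6\rho\nu(y)=\eta\nu(y)$. Hence $K$ is a channel, and
\[
V'K=(1-\eta)(V-\Delta+H)+\eta\one\nu=U_C+(1-\eta)(H-\Delta).
\]
It follows that $\delta(V',U_C)\leq\epsilon/2$.
\end{proof}

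We now prove the proposition with $\zeta=2^{-h-1}\epsilon$. We show by induction
on the size of $C$ that $\delta(W_C,U_C)\leq\epsilon$, which implies
$\tau(W_C)\geq\beta/2-\epsilon\geq\beta/4$. At a leaf, this deficiency is zero.

For any other clade $C$, replace each input $U_{C'}$ by a best approximation of
the form $W_{C'}K'$. By induction, these replacements satisfy the hypothesis of
Lemma~\ref{lem:block}, and they are exact at leaves. Induction also shows that
Equation~\eqref{eq:onestep} applies at each of the fewer than $2^h$ expanded
vertices. Applying it from the bottom up, together with $\delta(W,N_vW)=0$,
gives $\delta(W_C,V')\leq2^h\zeta=\epsilon/2$. Lemma~\ref{lem:block} and the
triangle inequality complete the induction. \qed

\subsection{Proof of Proposition~\ref{prop:main}}\label{app:main}

\subsubsection{Two Lemmas}

We use three elementary facts about clades. Two clades are disjoint, are nested,
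or together cover $T$. A proper subclade of $C$ lies in a child clade of $C$.
The roots of disjoint clades are the leaves of the subtree that they span, so
four disjoint clades display exactly one quartet, with a nonempty middle path.

Call a candidate \emph{valid} if its nonroot nodes $F$ can be assigned clades
$C(F)$ of $T$ so that:
\begin{enumerate}[label=(V\arabic*)]
\item each leaf is assigned its own singleton clade;
\item the clades of the two children of a nonroot node $F$ lie in different
child clades of $C(F)$;
\item the clades of the two children of the root are disjoint.
\end{enumerate}
Its \emph{domain} is the union of the two clades in (V3). A single leaf is valid
and is its own domain. Each nonroot node $F$ of a valid candidate is valid, with
domain contained in $C(F)$. The \emph{true} candidates are the clades of $T$,
viewed as rooted trees, and the joins of two complementary clades. They are all
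valid.

\begin{lemma}[Keys]\label{lem:keys}
The key of a valid candidate determines the two clades in (V3), and hence its
domain. A true candidate has strictly more leaves than any other valid candidate
with the same key. A valid candidate with $n$ leaves equals $T$ once its root is
suppressed.
\end{lemma}

\begin{proof}
Consider a valid join $A\vee B$. If $\ell(A)=\{a\}$, then $C(A)=\{a\}$. If
$\ell(A)=\{a,a'\}$, take $b\in\ell(B)$. By (V2) and (V3), $C(A)$ is the clade
that is rooted at the median of $a,a',b$ and excludes $b$. This proves the first
claim. Next, induction using (V2) shows that a node $F$ containing all leaves of
$C(F)$ equals $C(F)$ as a rooted tree. This proves the second claim. It also
proves the third, because two disjoint clades containing all $n$ leaves are
complementary.
\end{proof}

\begin{lemma}[Stable identification from three measurements]\label{lem:three}
There is a constant $c_\Theta$ such that any $\vartheta,\vartheta'\in\Theta$
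satisfy
$|\vartheta-\vartheta'|_1\leq c_\Theta|\Phi(\vartheta)-\Phi(\vartheta')|_1$
after a permutation of the latent states of $\vartheta'$.
\end{lemma}

\begin{proof}
If a three-way array is a sum of $q$ rank-one terms whose three factor matrices
have rank $q$, then these terms are unique up to order \citep{kruskal77}. Since
channels have unit row sums, $\Phi$ is injective on $\Theta$ up to permutation.

Suppose that the derivative of $\Phi$ vanishes in a direction
$(\dot p,\dot G_1,\dot G_2,\dot G_3)$ with $\dot G_j\one=0$. Contract its second
and third indices with the $x$th columns of right inverses of $G_2$ and $G_3$.
This gives $p(x)\dot G_1(x,\cdot)+t_xG_1(x,\cdot)=0$ for some scalar $t_x$.
Summing the entries shows that $t_x=0$, so $\dot G_1=0$. Likewise
$\dot G_2=\dot G_3=0$, and then $\dot p=0$.

If the lemma failed, there would be a sequence of optimally relabeled pairs with
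$|\Phi(\vartheta)-\Phi(\vartheta')|_1/|\vartheta-\vartheta'|_1\to0$. By
compactness and injectivity, both members converge to one point along a
subsequence. A limit of their normalized differences would be a nonzero
direction of the kind just excluded.
\end{proof}

\subsubsection{Analysis of the Estimator}

Take $\zeta$ from Proposition~\ref{prop:stable}, and set
\begin{equation}\label{eq:constants}
\beta_0=\frac\beta4,\qquad
L=\Bigl\lceil\frac{4q}{\alpha^5\beta_0\zeta}\Bigr\rceil,\qquad
m=(L+1)^q,\qquad \gamma=\frac{\alpha^9\beta_0^2}{2m^2}.
\end{equation}
All constants below depend only on $(q,\alpha,\beta,\eta)$.

\paragraph{STEP 1: Controlling the adaptive choice of candidates.}
Consider an \emph{oracle run} of the first step of the estimator, which also
discards every invalid join before making its selections. Let $A_{\kappa,t}$ be
its entry with key $\kappa$ in round $t$, if there is one. By
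Lemma~\ref{lem:keys}, the domain of this entry is determined by $\kappa$.

We claim that $A_{\kappa,t}$, including whether it exists, depends only on the
data in this domain and is invariant under permutations of the sites. Indeed,
both children of a valid join with key $\kappa$ have domains inside that of
$\kappa$. Its test uses only empirical frequencies computed from its own leaves,
and it competes only with joins that have the same key. The claim follows by
induction on $t$.

Consequently, the sequence carried by $A_{\kappa,t}$ is a proxy for every clade
that contains the domain of $\kappa$. We use a constant sequence when the entry
does not exist. The sequence $Y_C$ of each true clade is also a proxy for $C$.
We thus have a nonrandom list of $n^{O(1)}$ pairs of a clade and a proxy for it.
By a union bound, with probability at least $1-e^{-s}$, the approximation in
Proposition~\ref{prop:reuse} holds for every admissible choice from this list,
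with
\[
\xi=c_3\sqrt{(\log n+s)/k}.
\]
We work on this event. Taking $c$ large makes $\xi$ smaller than any given
constant.

\paragraph{STEP 2: Resolving quartets.}
Consider four listed proxies for disjoint clades, with roots $v_i$ and empirical
channels $W_i$. Suppose that the first condition in Equation~\eqref{eq:test}
holds. The empirical joint matrix of proxies $i$ and $j$ is within $\xi$, in
$\ell_1$ and hence in operator norm, of
\[
W_i^\top P_{v_iv_j}W_j=B_i^\top R_{v_iv_j}B_j,\qquad B_i=D_{v_i}^{1/2}W_i .
\]
The product of the top $q$ singular values of this matrix is
$\exp\{-d(v_i,v_j)-b_i-b_j\}$, where $b_i=-\frac12\log\det(B_iB_i^\top)$. For
$\xi\leq\gamma/2$, Weyl's inequality gives
\[
|\widehat d_{ij}-d(v_i,v_j)-b_i-b_j|\leq2q\xi/\gamma .
\]
The terms $b_i$ contribute equally to the three sums in
Equation~\eqref{eq:test}. The middle path of the quartet has length at least
$-\log(1-\alpha)\geq\alpha$. Hence, for $\xi\leq\alpha\gamma/(8q)$, the quartet
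displayed by the four clades in $T$ has the strictly smallest sum.

\paragraph{STEP 3: Showing that every passing join is valid.}
Let $A$ and $B$ be oracle entries whose join passes. Give their nonroot nodes
the clades supplied by validity. The \emph{top nodes} of $A$ are its two
children, or $A$ itself with its singleton clade if $A$ is a leaf, and similarly
for $B$. Every node involved is an oracle entry whose domain lies in its clade.
Step 2 therefore gives the following statement.
\begin{quote}
$(*)$ Any four of these nodes that have depth at most four in $A\vee B$ and
have disjoint clades display the same quartet in $A\vee B$ as their clades do in
$T$.
\end{quote}

We first show that no top nodes $A_1$ of $A$ and $B_1$ of $B$ satisfy
$C(B_1)\subseteq C(A_1)$. Suppose otherwise. Since $A$ and $B$ share no leaf,
$A_1$ is not a leaf. Let $A_{11},A_{12}$ be its children and $A_2$ its sibling.
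If the inclusion is strict, put $G=B_1$. If not, $B_1$ is not a leaf either, and
we let $G$ be one of its children. In both cases, $C(G)$ lies in a child clade
$C^*$ of $C(A_1)$, which we may take to be the one containing $C(A_{11})$.

Put $F=A_{11}$. The clades $C(F)$ and $C(G)$ lie in $C^*$, so they are disjoint
or nested. If they are equal, replace $F$ and $G$ by children lying in different
child clades. If one strictly contains the other, replace the node with the
larger clade by its child in the child clade that avoids the smaller one. These
children exist because $F$ and $G$ share no leaf. Now $C(F)$ and $C(G)$ are
disjoint subsets of $C^*$, and both nodes have depth at most four in $A\vee B$.
The clades $C(A_{12})$ and $C(A_2)$ are disjoint and lie outside $C^*$. Thus $T$
displays $FG|A_{12}A_2$, whereas $A\vee B$ displays $FA_{12}|GA_2$. This
contradicts $(*)$. The reverse inclusion is excluded by symmetry.

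Next, suppose that $C(A_1)$ and $C(B_1)$ cover $T$. Then $A$ and $B$ are not
both leaves, so one of them, say $A$, has a second top node $A_2$. Its clade
lies in $C(B_1)$, which we have just excluded. The clades of all top nodes are
therefore disjoint.

If there are four top nodes, $(*)$ shows that $T$ displays $A_1A_2|B_1B_2$. We
assign to $A$ and $B$ the clades rooted at the two ends of the middle path and
pointing away from it. If there are three, say with $B$ a leaf, we assign to $A$
the clade that is rooted at the median of the three roots and excludes $B$. If
there are two, both are leaves. In each case, (V1)--(V3) hold for $A\vee B$.

Thus the oracle never discards a passing join. By induction on $t$, the actual
run and the oracle run coincide.

\paragraph{STEP 4: Showing that true clades have informative proxies.}
Let $W_C$ be the empirical channel of $Y_C$. At a leaf, $W_C=(I\ \,0)$, because
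every state occurs when $\xi<\alpha$. We verify Equation~\eqref{eq:onestep},
writing $W_j=W_{C_j}$ and assuming $\tau(W_j)\geq\beta_0$.

First, a good compression of $W_1$ exists. Put $w(y)=\sum_xW_1(x,y)$, so that
$\sum_yw(y)=q$. When $w(y)>0$, map $y$ to the vector
$(\lfloor LW_1(x,y)/w(y)\rfloor)_{x\in[q]}$, and map other symbols arbitrarily.
This defines a map $c_0$ with at most $m$ values. Let $K_0$ resample within each
fiber of $c_0$ in proportion to $w$. Each entry in column $y$ of
$W_1-W_1c_0K_0$ is at most $w(y)/L$ in absolute value, so
$\|W_1-W_1c_0K_0\|\leq q/L$.

Second, the observable criterion finds a comparable compression. The matrix
$\widehat P_{C_2C_1}$ is within $\xi$ of $G^\top D_{v_1}W_1$, where
$G=M_{v_1v_2}W_2$ has $\tau(G)\geq\alpha^4\beta_0$. For every matrix $E$ with
$q$ rows, applying the definition of $\tau$ to each column gives
\[
\alpha^5\beta_0\|E\|\leq|G^\top D_{v_1}E|_1\leq\|E\| .
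\]
The criterion in Equation~\eqref{eq:compress} differs from
$|G^\top D_{v_1}(W_1-W_1cK)|_1$ by at most $2\xi$, uniformly in $(c,K)$. Its
minimizer $\widehat c_1$ therefore satisfies
\[
\delta(W_1\widehat c_1,W_1)\leq\frac{q/L+4\xi}{\alpha^5\beta_0},
\]
and the same bound holds for the other child.

Finally, put
$H=(M_{vv_1}W_1\widehat c_1)\odot(M_{vv_2}W_2\widehat c_2)$. Step 1 controls the
empirical law of $(X_v,Y_{C_1},Y_{C_2})$. Applying the two compression maps
shows that the empirical law of $(X_v,Y_C)$ is within $\xi$ of $D_vH$. Its first
marginal is then within $\xi$ of $p_v$, and so $\|W_C-H\|\leq2\xi/\alpha$. The
left side of Equation~\eqref{eq:onestep} is thus at most
$\zeta/2+O(\xi)\leq\zeta$. Proposition~\ref{prop:stable} gives
$\tau(W_C)\geq\beta_0$ for every clade.

\paragraph{STEP 5: Recovering the tree.}
Since $|\cY|=m^2$, Step 4 implies $\sigma_q(W_C)\geq\beta_0/m$. Two nodes
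compared in the test of a true join are disjoint clades $C,C'$ whose roots are
at most eight edges apart. Hence $\sigma_q(P_{v_Cv_{C'}})\geq\alpha^9$, and
\[
\sigma_q(\widehat P_{CC'})\geq\alpha^9\beta_0^2/m^2-\xi\geq\gamma .
\]
By Step 2, every true join passes. By Step 3 and Lemma~\ref{lem:keys}, no other
candidate displaces it. Induction shows that $\cL_t$ contains every true
candidate of height at most $t$. In particular, $\cL_n$ has a member with $n$
leaves, and Lemma~\ref{lem:keys} gives $\widehat T=T$.

\paragraph{STEP 6: Recovering the transition matrices.}
Let $v$ be an internal vertex, and let $C_1,C_2,C_3$ be the components of $T-v$,
with roots $v_1,v_2,v_3$. Put $G_j=M_{vv_j}W_{C_j}$ and
$\vartheta=(p_v,G_1,G_2,G_3)$. The empirical law of the three proxies is within
$\xi$ of $\Phi(\vartheta)$. Since $p_v\geq\alpha$ and
$\tau(G_j)\geq\alpha^2\beta/4$, rounding $\vartheta$ gives a grid point of
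$\Theta$ at distance $O(1/k)$. The fitted value thus satisfies
$|\Phi(\widehat\vartheta)-\Phi(\vartheta)|_1=O(\xi)$. By Lemma~\ref{lem:three},
$|\widehat\vartheta-\vartheta|_1=O(\xi)$ after one relabeling at $v$.

For an edge $uv$, let $G,G'$ be the channels estimated by
$\widehat G,\widehat G'$. The matrix $\widehat P_{CC'}$ is within $\xi$ of
$G^\top P_{uv}G'$. The $q$th singular values of $G$ and $G'$ are bounded below,
so their pseudoinverses are bounded and are estimated with error $O(\xi)$. The
last step of the estimator therefore recovers $P_{uv}$ with error $O(\xi)$. The
row sums of $P_{uv}$ are at least $\alpha$, so the same holds for $M_{uv}$.

There are $n$ rounds with at most $n^8$ joins each. Every compression requires a
bounded number of linear programs of bounded size, and every grid has $k^{O(1)}$
points. The running time is therefore polynomial. The statement for $q=2$
follows from Proposition~\ref{prop:suff}(i). \qed

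\subsection{Proof of Proposition~\ref{prop:lower}}\label{app:lower}

\paragraph{STEP 1: Checking the transition matrices.}
The matrices $\one p$, $\Pi-\one p$, and $I-\Pi$ are complementary orthogonal
projections in $L^2(p)$. Denote the ranges of the last two by $\mathcal H_a$ and
$\mathcal H_b$. Both are nonzero. The matrix $\Gamma$ is an isometry of
$\mathcal H_b$ and vanishes on its orthogonal complement.

For $a,b\in(0,1)$, the matrix $M(a,b)$ is the exponential of
$Q(a,b)=(\log a)(\Pi-\one p)+(\log b)(I-\Pi)$. The rows of $Q(a,b)$ sum to zero.
Its off-diagonal entries within $\cB$ equal $(\frac14\log a-\log b)/r$, and its
other off-diagonal entries are positive. Thus $Q(a,b)$ is a rate matrix when
$b^4\leq a$, which covers all edges outside level $h+1$. The matrices at level
$h+1$ have positive entries and unit row sums by inspection. For $q\geq4$, we
have $\Gamma^2=-(I-\Pi)$, and so
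\[
M(0.95,0)\pm\Gamma/20=\exp\{Q(0.95,0.05)\pm(\pi/2)\Gamma\}.
\]
The exponent is a rate matrix because
$(\frac14\log0.95+\log20)/3>0.99>\pi/(2\sqrt3)$.

All the matrices preserve $p$, and their absolute determinants take finitely
many values in $(0,1)$. Assumption~\ref{ass:nondeg} follows.

\paragraph{STEP 2: Verifying solvability.}
Fix either $\mathcal H_a$ or $\mathcal H_b$. On this space, each noisy matrix at
level $j$ acts as $\theta_j$ times an isometry, for some $\theta_j>0$. By
Lemma~\ref{lem:linear}(a), at a vertex of height $j$, every unit vector $\psi$
of this space has an unbiased estimator from the leaves below, with second
moment $\mu_j$ given by
\[
\mu_0=1,\qquad \mu_j=\frac12+\frac{\mu_{j-1}}{2\theta_j^2}.
\]
On $\mathcal H_a$, we have $2\theta_j^2\geq2(0.99\cdot0.9)^2>1.5$ for
$j\leq5h+1$. Hence $\mu_j\leq2$ at these heights.

On $\mathcal H_b$, the first $h$ levels have
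$2\theta_j^2=2(0.99\cdot0.25)^2>1/8.2$, so $\mu_{h+1}=O(8.2^h)$. The next $4h$
levels after level $h+1$ have $2\theta_j^2>1.75$. Since $1.75^4>8.2$, we obtain
$\mu_{5h+1}=O(1)$. The remaining levels have
$2\theta_j^2=2(0.99\cdot0.75)^2>1.1$, so $\mu_j$ stays bounded.

Thus, for each downward clade in the four subtrees, some centered unit vector
$\psi$ has an unbiased estimator with bounded second moment. Every other clade
has a downward child clade. It inherits the same property, because the noisy
edge matrices have bounded inverses. A centered function with variance one has
$\psi(x)-\psi(x')\geq2$ for some $x,x'$. Applying Lemma~\ref{lem:linear}(b) to
the difference of the point masses at $x$ and $x'$ proves
Assumption~\ref{ass:weak}, with $\beta$ independent of $h$ and of the signs.

\paragraph{STEP 3: Bounding the signal in the lowest levels.}
We now use the model without added noise. For a vertex of height $j\leq h$, let
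$G_x$ be the law of the leaves below it given its state $x$. Write
$\langle\cdot\rangle$ for the average over $x\in\cB$. For $x\in\cB$, define
\[
\bar G=\langle G_x\rangle,\qquad g_x=G_x/\bar G-1,\qquad
e_j=\sum_y\bar G(y)g_x(y)^2,
\]
with $g_x=0$ where $\bar G=0$. By symmetry, $e_j$ does not depend on $x$, and
$e_0=r-1\leq2$.

Put $(a,b)=(0.9,0.25)$. Adding one edge above the vertex gives laws $G_x'$ with
$G_x'-\bar G'=b(G_x-\bar G)$ and $\bar G'\geq a\bar G$. Hence $g_x'=tg_x$ for a
function $0\leq t\leq b/a$ that does not depend on $x$. The corresponding second
moment satisfies $e'\leq(b^2/a)e_j$.

At the parent, the density of the leaf law with respect to
$\bar G'\otimes\bar G'$ is $f_x=(1+g_x'(y_1))(1+g_x'(y_2))$. Since
$\langle g_x\rangle=0$ and $g_x\geq-1$, we have
$\langle g_x(y_1)g_x(y_2)\rangle\geq-1$. Therefore
$\bar f=\langle f_x\rangle\geq1-b^2/a^2$. Taking expectations under
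$\bar G'\otimes\bar G'$ gives
\[
e_{j+1}=\E\frac{\langle(f_x-\bar f)^2\rangle}{\bar f}
\leq\frac{\E\langle(f_x-1)^2\rangle}{1-b^2/a^2}
=\frac{2e'+e'^2}{1-b^2/a^2}.
\]
When $e_j\leq2$, the right side is at most
$\frac5{72}\cdot\frac{154}{72}\cdot\frac{324}{299}\,e_j\leq e_j/6$. Thus
$e_h\leq2\cdot6^{-h}$.

\paragraph{STEP 4: Averaging over the signs.}
Fix the central topology, and draw the signs $s_e$ independently and uniformly,
once for all $k$ sites. Let $\mathbb P$ be the resulting law of the data. Let
$\mathbb P_0$ be the law obtained by setting every $s_e$ to zero. The states at
heights $h+1$ and above, including the central vertices, have the same law in
both models, and we condition on them. The data below the $8\cdot32^h$ edges at
level $h+1$ are then independent under both laws.

Consider one such edge and one site at which its upper endpoint has state $x$.
With $G$ denoting the channel at height $h$, the leaves below the edge have law
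$H_x(1+s_e\phi_x)$, where $H=M(0.95,0)G$ and $\phi_x=(\Gamma G)_x/(20H_x)$. The
function $\phi_x$ has mean zero under $H_x$ and vanishes if $x\notin\cB$. For
$x\in\cB$, we have $H_x\geq0.95\bar G$. Moreover, row $x$ of $\Gamma/20$ is
supported on $\cB$, sums to zero, and has $\ell_1$ norm at most $0.1$. Hence
\[
\chi_x:=\sum_yH_x(y)\phi_x(y)^2\leq0.01\,e_h/0.95\leq6^{-h}.
\]
If the upper states at the $k$ sites are $x_1,\ldots,x_k$, the likelihood ratio
for the data below this edge is
$\frac12\sum_{s=\pm1}\prod_{i=1}^k(1+s\phi_{x_i}(y_i))$. Its second moment under
$\mathbb P_0$ is
\[
\frac12\Bigl\{\prod_{i=1}^k(1+\chi_{x_i})+\prod_{i=1}^k(1-\chi_{x_i})\Bigr\}
\leq\cosh(k6^{-h})\leq\exp(k^236^{-h}/2).
\]
The Kullback--Leibler divergence is at most the logarithm of this second moment.
We sum over the edges, remove the conditioning by convexity, and apply Pinsker's
inequality to obtain
\[
d_{\mathrm{TV}}(\mathbb P,\mathbb P_0)\leq\sqrt2\,k\,(8/9)^{h/2}.
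\]

\paragraph{STEP 5: Coupling the three topologies.}
Merge $\cB$ into a single state. Under $\mathbb P_0$, the data depend on the
states at height $h+1$ only through their merged values. These values form a
Markov chain on the tree. An edge with matrix $M(a,b)$ copies the merged value
with probability $a$ and otherwise draws a fresh stationary value.

Use the same copy indicators and fresh draws within the four subtrees for all
three topologies. The probability that, at some site, a path of copying edges
connects one of the four roots to height $5h+1$ is at most
$4k(2\cdot0.4)^h$. Outside this event, the merged values at height $5h+1$ agree
under all three topologies, and the data can be coupled to agree as well.

Averaged over the topology and the signs, the success probability of any
estimator is therefore at most
\[
\frac13+4k(0.8)^h+\sqrt2\,k\,(8/9)^{h/2}.
\]
Since $k\leq n^{1/100}=O(1.043^h)$ and $1.043\sqrt{8/9}<1$, this bound is
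$1/3+o(1)$. At least one choice of topology and signs has success probability no
larger than the average. \qed

\end{document}
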